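\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fI}{\mathfrak{i}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\nabla}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\underline{\it #1}}

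\begin{document}

\title[Relaxation for the nonlinear Fokker-Planck equation]{Uniform moment bounds and relaxation for large solutions of the nonlinear Fokker-Planck equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the kinetic Fokker-Planck equation on the three-dimensional torus whose drift and diffusion are given by the bulk velocity and the temperature of the solution itself. For bounded data of any size with finite velocity moments, vacuum allowed, we prove that all moments of every entropy solution stay bounded for all time, and that the solution converges in weighted $L^1$ to the Maxwellian with the same mass, momentum and energy. No time-uniform bound is assumed.

The proof combines a velocity-weighted $H$-theorem with an averaging estimate for the level sets of the solution. Together they prevent energy from escaping to infinite velocities.
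\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is concerned with the long time behavior of large solutions to the equation
\begin{equation}\label{e:FP}
\partial_t f+v\cdot\n_x f=\n_v\cdot\big(\theta\n_v f+(v-u)f\big),\qquad x\in\T^3=\R^3/\mathbb{Z}^3,\ v\in\R^3 .
\end{equation}
The coefficients are the macroscopic fields of $f$,
\[
\rho=\int f\,dv,\qquad \rho u=\int vf\,dv,\qquad 3\rho\theta=\int|v-u|^2f\,dv,
\]
with $u=0$, $\theta=0$ in vacuum. Like the operators of Boltzmann and Landau, the right hand side conserves mass, momentum and energy, produces entropy, and vanishes exactly on the Maxwellians
\[
M_{\rho,u,\theta}=\rho(2\pi\theta)^{-3/2}e^{-|v-u|^2/2\theta}.
\]
One therefore expects every solution to relax to the Maxwellian selected by the conservation laws. To our knowledge this has been established only in perturbative regimes. Our goal is to prove it for data of arbitrary size.

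The model was proposed by Dougherty \cite{Do} as a conservative version of the Lenard-Bernstein operator \cite{LB}, and it is a standard substitute for the Landau equation, see \cite{Vi}. Global weak solutions with large data were constructed by Carlen and Gangbo \cite{CG}, by Choi, Hwang and Yoo \cite{CHY}, and in bounded domains by Choi and Song \cite{CS}. In these works the bounds on moments beyond the energy depend on the time interval.

Relaxation near a Maxwellian was proved by Liao and Yang \cite{LY}. Song \cite{So} recently obtained exponential relaxation in a bounded domain for data close to a radial, spatially homogeneous profile. Far from equilibrium, two kinds of results are available for related energy conserving equations. The first kind gives rates, but assumes time-uniform bounds on the solution. This is the case in the theory of Desvillettes and Villani \cite{DV}, and in the recent work of Lee \cite{Le}, where the density of a BGK solution is assumed bounded. The second kind, due to Desvillettes \cite{De} and Lions \cite{Li}, is unconditional, but only gives convergence to some Maxwellian along subsequences of times. A vanishing fraction of the mass could carry part of the energy to infinite velocities, so the limit could be too cold and could depend on the subsequence. We rule this out for \eqref{e:FP}.

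By homogeneity and Galilean invariance we may normalize the data so that
\begin{equation}\label{e:data}
0\le f_0\in L^\infty\cap\bigcap_{q\ge0}L^1_q,\qquad \iint(1,v,|v|^2)f_0\,dv\,dx=(1,0,3\theta_0).
\end{equation}
Entropy solutions are defined in Section~\ref{ss:def}. They include all classical solutions which decay rapidly in $v$, locally uniformly in time.

\begin{theorem}\label{t:main}
For any $f_0$ satisfying \eqref{e:data} the equation \eqref{e:FP} has a global entropy solution. Every entropy solution satisfies, for all $q\ge0$,
\begin{equation}\label{e:main}
\sup_{t\ge0}\|f(t)\|_{L^1_q}<\infty,\qquad \lim_{t\to\infty}\|f(t)-M_{1,0,\theta_0}\|_{L^1_q}=0 .
\end{equation}
Moreover, for each $0<\beta<1$ there is $C=C(f,q,\beta)$ such that
\begin{equation}\label{e:rate}
\frac1T\int_0^T\|f(t)-M_{1,0,\theta_0}\|_{L^1_q}\,dt\le C(\log T)^{-\beta},\qquad T\ge2 .
\end{equation}
\end{theorem}

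Existence is proved in Section~\ref{s:exist}. The assertions \eqref{e:main} are deduced in Section~\ref{ss:proof} from Propositions~\ref{p:set}--\ref{p:disp}, and \eqref{e:rate} is proved in Section~\ref{ss:rate}.

There are two main obstacles. First, entropy production does not control the exchange of energy. A gas with thermal speed $\kappa\gg1$ can absorb energy $\kappa^2$ per particle while producing only one unit of entropy. We therefore prove an $H$-theorem with a velocity weight for the part of $f$ lying above a fixed barrier. Weighted and truncated entropies have been used for the homogeneous Landau equation in \cite{CDH,GGIV}. What we need here is a cancellation that survives when $u$ is large. It leaves an error proportional to the temperature, supported on the set of points $(t,x)$ where the macroscopic fields are far from equilibrium.

Second, on that set $\theta$ is rough, unbounded and degenerate, so neither hypoelliptic estimates nor a Duhamel formula are available. Instead we renormalize the equation at each dyadic height and speed, and apply an averaging estimate based on the multiplier of Jabin, Lin and Tadmor \cite{JLT}. A high level set has small volume. It can fill a ball of velocities only at high spatial frequencies, and these disperse. This gains a power of the height and the speed, which absorbs the error.

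\subsection{Notation}
We write $z=(t,x)$, $\cT=\partial_t+v\cdot\n_x$, $\n=\n_v$, $\jap v=(1+|v|^2)^{1/2}$, $\|f\|_{L^1_q}=\|\jap v^qf\|_{L^1_{x,v}}$, and $M_f=M_{\rho,u,\theta}$. Integrals without a differential are taken in $v$. A bar denotes the average over $\T^3$, and $\|\mu\|$ is the total variation of a measure. Fix a smooth radial $\phi_0$ with $\one_{B_1}\le\phi_0\le\one_{B_2}$, and define the Fourier multipliers
\[
S_\kappa=\phi_0(\kappa D_v),\qquad P_k=1-\phi_0(D_x/k).
\]
Where $\rho>0$ we set
\[
\omega=\frac{v-u}{\sqrt\theta},\qquad \eta=\sqrt\theta\,\n\log f,\qquad \xi=\eta+\omega,\qquad \fd=\int f|\xi|^2 .
\]
Then $J:=\theta\n f+(v-u)f=\sqrt\theta f\xi$, $\ f\eta\cdot\omega=(v-u)\cdot\n f$, and $\int f|\omega|^2=3\rho$. Integrals against $f$ are zero in vacuum.

\section{Entropy solutions and description of the results}

\subsection{Entropy solutions}\label{ss:def}
Whether weak solutions of \eqref{e:FP} obey the chain rule is raised as an open question in \cite{CS}. We only need the one-sided version customary for degenerate parabolic equations, cf.\ \cite{CP}.

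\begin{definition}\label{d:sol}
A weakly continuous map $f:[0,\infty)\to L^1_{x,v}$ with $f\ge0$ and $f(0)=f_0$ is an \emph{entropy solution} if, for all $T$ and $q$,
\begin{equation}\label{e:class}
f\in L^\infty(0,T;L^\infty\cap L^1_q),\qquad \jap v^q\n\sqrt{\theta f}\in L^2((0,T)\times\T^3\times\R^3),
\end{equation}
and if, for every smooth $\Psi(s,v)$ which is convex in $s$ and vanishes at $s=0$,
\begin{equation}\label{e:mu}
\mu_\Psi:=\n\cdot(\psi J)-J\cdot\n\psi-\cT\Psi(f,v)\ge0,\qquad \psi=\partial_s\Psi(f,v),
\end{equation}
in the sense of distributions for $t>0$.
\end{definition}

The choice $\Psi=\pm s$ gives \eqref{e:FP}. The map $\Psi\mapsto\mu_\Psi$ is linear and makes sense without convexity, so
\begin{equation}\label{e:compare}
|\mu_\Phi|\le\mu_\Psi\quad\text{whenever both } \Psi\pm\Phi \text{ are convex in } s .
\end{equation}

\subsection{Conservation laws and the $H$-theorem}\label{ss:H}
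We also use two non-smooth entropies. One is $s\log s$. The other has $\psi=\jap v^N\log_+(f/W)$, where $W(v)$ is smooth and $\n\log W$ is bounded. To reach the first, replace $\log s$ in $\psi$ by $\log(s+1/n)$. To reach the second, replace the positive part by a smooth convex function which vanishes on $(-\infty,0]$ and has slope $1$ on $[1/n,\infty)$. In both cases, uniformly in $n$,
\[
|\psi J|+|J\cdot\n\psi|\lesssim\jap v^qf|\xi|\big(|\eta|+\sqrt\theta\,(1+|\log f|)\big)
\]
for some $q$. This is integrable on bounded time intervals, by \eqref{e:class}, the bound $f\log^2f\lesssim\sqrt f$, and Jensen's inequality
\begin{equation}\label{e:jensen}
\rho\,(|u|^2+\theta)^{q/2}\lesssim\int|v|^qf,\qquad q\ge2 .
\end{equation}
Hence \eqref{e:mu} holds for both entropies. So does \eqref{e:compare}, provided $\Phi$ vanishes for small $s$ in the first case and for $s\le2W$ in the second. We may also integrate over the phase space. For almost every interval $I=(t_0,t_1)$,
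\begin{equation}\label{e:law}
\iint\Psi(f,v)\,dv\,dx\,\Big|_{t_0}^{t_1}+\int_{I\times\T^3}\int J\cdot\n\psi\,dv\,dz+\|\one_I\mu_\Psi\|=0 .
\end{equation}
Taking $\psi=1,v,|v|^2$ gives the conservation laws. Taking $\Psi=s\log s$, and writing $\mu_0$ for its measure, gives
\begin{equation}\label{e:H}
\sup_{t\ge0}\iint f\,(\jap v^2+|\log f|)\,dv\,dx<\infty,\qquad \int_0^\infty\!\!\int_{\T^3}\fd\,dx\,dt+\|\mu_0\|<\infty .
\end{equation}
The Gaussian logarithmic Sobolev inequality \cite{Gr} yields, at each $z$,
\begin{equation}\label{e:LSI}
\int\big(\sqrt f-\sqrt{M_f}\big)^2\le\int\Big(f\log\frac f{M_f}-f+M_f\Big)\le\frac{\fd}2,\qquad \int|f-M_f|\le2\sqrt{\rho\fd}.
\end{equation}
Except in Section~\ref{s:exist} and the Appendix, $f$ is from now on a fixed entropy solution, and constants may depend on it.

\subsection{Relaxation of the bulk}
The first step follows the compactness method of \cite{De,Li}.

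\begin{proposition}\label{p:set}
There is $\theta_->0$ such that the $L^1$-distance from $f(t)$ to $\cM=\{M_{1,0,\vartheta}:\theta_-\le\vartheta\le\theta_0\}$ tends to zero as $t\to\infty$.
\end{proposition}

A function of $v$ within $L^1$-distance $1/8$ of $\cM$ has mass at least $1/2$ outside every ball of a fixed small radius. So its temperature is at least some $c_1\in(0,\theta_-)$. Given $C_1>3\theta_0$, we call a point $z$, or its Maxwellian, \emph{good} if
\[
\tfrac12\le\rho\le2,\qquad\theta\ge c_1,\qquad\rho\,(|u|^2+3\theta)\le C_1 .
\]
Let $E$ be the set of the remaining, \emph{bad}, points, and let $E_t$ be its time slices. We write $E_I$ and $E_I^c$ for the sets of bad and good points in $I\times\T^3$. By Proposition~\ref{p:set} and Chebyshev's inequality,
\begin{equation}\label{e:Et}
\limsup_{t\to\infty}|E_t|\le3\theta_0/C_1 .
\end{equation}
In the next three propositions the constants do not depend on the length of $I$.

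\begin{proposition}\label{p:bad}
For every $\delta>0$ there are $t_\delta$ and $C_\delta$ such that, for all bounded $I\subset(t_\delta,\infty)$,
\[
|E_I|\le\delta\int_{E_I}\rho\theta\,dz+C_\delta .
\]
\end{proposition}

\subsection{Weighted $H$-theorem and dispersion}
Fix $N\ge2$ and $\e=1/1200$. Choose $K\ge1$, depending on $C_1$, so that for some $c>0$
\begin{equation}\label{e:W}
W(v):=Ke^{-\jap v^\e}\ge e^{1+c\jap v^2}M(v)\quad\text{for every good Maxwellian }M .
\end{equation}
We set
\begin{gather*}
w=\jap v^N,\qquad\varphi=\jap v^{N+\e},\qquad h=\log(f/W),\qquad\Omega=\{v:f>W\},\\
a=\jap u^{N/2},\qquad\xi_w=\sqrt w\,\eta+a\omega,\qquad r=\jap v+\jap u+\sqrt\theta,\qquad y=(\theta+|v-u|^2)\,r^{N-2}.
\end{gather*}
Our entropy is $\Psi_N=w\,(s\log(s/W)-s+W)\one_{s>W}\ge0$, for which $\psi=wh_+$. We denote its measure by $\mu_N$ and its production by $\Pi(z)=\int_\Omega J\cdot\n(wh)$. The production is compared with
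\[
\fb=\int_{f>2W}f\,(|\xi_w|^2+y),\qquad\fp=\int_{f>2W}f\varphi,\qquad\fe=\int f\jap v^{N-2}\min(\theta,\jap v^2)\,(\jap v+f)^\e .
\]
All three are integrable on bounded time intervals.

\begin{proposition}\label{p:H}
There are $c,C>0$, and a constant $C_0$ depending only on $N$, such that almost everywhere
\begin{align}
\Pi&\ge c\,\fb+\tfrac\e8\,\fp-C\fd&&\text{at good points},\label{e:Hgood}\\
\Pi&\ge c\,(\fb+\rho\theta)-C_0\,\fe-C&&\text{at bad points}.\label{e:Hbad}
\end{align}
\end{proposition}

\begin{proposition}\label{p:disp}
Suppose $\sup_t\|f(t)\|_{L^1_N}<\infty$. There are $\varsigma_0,C_*>0$, depending only on $N$, with the following property. For every $\delta>0$ there is $C_\delta$ such that, for almost every bounded $I$ with $\varsigma:=\sup_{t\in I}|E_t|\le\varsigma_0$,
\[
\int_{E_I}\fe\,dz\le\delta\Big(\int_{I\times\T^3}\fb\,dz+\|\one_I\mu_N\|\Big)+C_*\varsigma\int_{E_I^c}\fp\,dz+C_\delta(1+|E_I|).
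\]
\end{proposition}

\subsection{Relaxation for large data}\label{ss:proof}
\begin{proof}[Proof of \eqref{e:main}]
Suppose the moment of order $N$ is bounded uniformly in time, as it is for $N=2$. We show that the moment of order $N+\e$ is too.

The constants $C_0$, $C_*$ and $\varsigma_0$ do not depend on $C_1$. By \eqref{e:Et} we can therefore choose $C_1$ so that $\varsigma\le\varsigma_0$ and $C_0C_*\varsigma\le\e/8$ whenever $t_0$ is large. Let $\cL=\iint\Psi_N(f,v)\,dv\,dx$. Insert Propositions~\ref{p:H} and \ref{p:disp}, with small $\delta$, into \eqref{e:law}. The terms with $\fb$, $\fp$ and $\mu_N$ are absorbed, and by \eqref{e:H} we obtain
\[
\cL(t_1)+c\int_{E_I}\rho\theta\,dz\le\cL(t_0)+C(1+|E_I|),
\]
with $c,C$ independent of $t_0,t_1$. Apply Proposition~\ref{p:bad} with $\delta=c/(2C)$, fix $t_0>t_\delta$, and let $t_1$ vary. We find that $\cL$ is essentially bounded and that
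\begin{equation}\label{e:finite}
|E|+\int_E\rho\theta\,dz<\infty .
\end{equation}
If $|v|$ is large and $f\ge e^{-\jap v^\e/2}$, then $\Psi_N\ge wf(h-1)\ge f\varphi/4$. Hence $\|f\|_{L^1_{N+\e}}\le4\cL+C$. The resulting bound extends to every $t$ by weak continuity.

By induction all moments are bounded. By interpolation, Proposition~\ref{p:set} then holds in every $L^1_q$. Conservation of energy forces $\vartheta\to\theta_0$.
\end{proof}

\section{Construction of entropy solutions}\label{s:exist}

The construction follows the lines of \cite{CHY,CS}. We include it to obtain \eqref{e:class} and \eqref{e:mu}.

\subsection{Approximation scheme}
Replace $u,\theta$ in \eqref{e:FP} by bounded measurable functions $\hat u,\hat\theta$ of $z$, with $\inf\hat\theta>0$. We use the classical linear theory, see \cite[Appendix A]{Dg} and the commutator lemma of \cite{DL}. There is a unique solution with $f\in C_tL^2$ and $\n f\in L^2_{t,x,v}$ on bounded intervals. It has finite moments, satisfies $0\le f\le e^{3t}\|f_0\|_\infty$, and obeys the chain rule
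\begin{equation}\label{e:chain}
\cT\Psi+\hat\theta\Psi_{ss}|\n f|^2=\Delta(\hat\theta\Psi)+\n\cdot\big((v-\hat u)\Psi-2\hat\theta\Psi_v\big)+\hat\theta\operatorname{tr}\Psi_{vv}-(v-\hat u)\cdot\Psi_v+3(f\Psi_s-\Psi).
\end{equation}
Subscripts denote partial derivatives of $\Psi$. The identity \eqref{e:chain} is $\mu_\Psi=0$ rearranged. Using $\Psi=\jap v^qs$ and $\Psi=\jap v^qs\log s$, with the usual cutoffs, we get
\begin{gather}
\frac d{dt}\|f\|_{L^1_q}\lesssim\iint f\,\big(\hat\theta\jap v^{q-2}+|\hat u|\jap v^{q-1}\big)\,dv\,dx,\label{e:mom}\\
\frac d{dt}\iint\jap v^qf\log f\,dv\,dx+4\iint\jap v^q\hat\theta|\n\sqrt f|^2\,dv\,dx\lesssim\iint\jap v^qf(1+|\log f|)(1+\hat\theta+|\hat u|)\,dv\,dx.\label{e:fish}
\end{gather}

For $n\ge1$ consider the closed convex set $\{|\hat u|\le n,\ 1/n\le\hat\theta\le n+1\}$ in $L^1((0,n)\times\T^3)$, and its self-map
\[
(\hat u,\hat\theta)\mapsto\Big(\lambda u,\ \lambda\theta+\frac1n\Big),\qquad\lambda=\min\Big\{1,\ \frac{n\rho}{1+\int\jap v^2f}\Big\},
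\]
where $\rho,u,\theta$ are the fields of the linear solution. By \eqref{e:mom}, \eqref{e:fish} and Corollary~\ref{c:comp}, the velocity moments of $f$ range over a relatively compact subset of $L^1_z$. So the map is compact, and it is continuous by uniqueness. Schauder's theorem gives a fixed point $(\hat u_n,\hat\theta_n)$ with solution $f_n$. By \eqref{e:jensen} and Gr\"onwall's lemma, the moments of $f_n$ are bounded uniformly in $n$ on bounded intervals. By \eqref{e:fish}, so are the $L^2$-norms of $\jap v^q\n(\hat\theta_nf_n)^{1/2}$.

\subsection{Passing to the limit}
Along a subsequence $f_n\rightharpoonup f$, and by Corollary~\ref{c:comp} the velocity averages converge strongly. On $\{\rho>0\}$ we have $\theta>0$, and we may assume that $(\hat u_n,\hat\theta_n)\to(u,\theta)$ almost everywhere there. On a bounded set of points $z$ where $\hat\theta_n\ge\delta$ for all $n\ge n_0$, the gradients $\n f_n$ are bounded in $L^1$. There $f_n$ is uniformly close to its mollification in $v$, and so it converges strongly. Such sets exhaust $\{\rho>0\}$, while on $\{\rho=0\}$ the mass of $f_n$ tends to zero. Thus $f_n\to f$ in $L^1$ on bounded time intervals.

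Locally in $v$, the functions under the derivatives in \eqref{e:chain} and the undifferentiated terms on its right are bounded by $Cf_n(1+\hat\theta_n+|\hat u_n|)$. They converge by \eqref{e:jensen} and Vitali's theorem. The remaining term $4f_n\Psi_{ss}|\n(\hat\theta_nf_n)^{1/2}|^2$ is lower semicontinuous if $\Psi$ is convex. This proves \eqref{e:class} and \eqref{e:mu}. Weak continuity and the initial condition follow from the equation.

\section{Relaxation of the bulk}

\subsection{Bounded renormalizations}
Let $\Gamma(0)=0$, $\Gamma'\in C_c^\infty(0,\infty)$ and $\chi\in C_c^\infty(\R^3)$. By \eqref{e:mu} and \eqref{e:compare}, the function $g=\chi\Gamma(f)$ satisfies
\begin{equation}\label{e:ren}
\cT g=\n\cdot j+\sigma-\chi\mu_\Gamma,\qquad j=\chi\Gamma'(f)J,\qquad\sigma=-\chi\Gamma''(f)f^2\xi\cdot\eta-\Gamma'(f)J\cdot\n\chi,
\end{equation}
with $|\mu_\Gamma|\lesssim\mu_0$. For a cutoff $0\le\tilde\chi\le1$ and a level $L$ we have
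\[
\int_{f<L}\tilde\chi f|\eta|^2=\int_{f<L}\tilde\chi f\xi\cdot\eta+\int\min(f,L)\,\n\cdot(\tilde\chi(v-u)),
\]
so the left side is $\lesssim\fd+1+\rho\theta$. Consequently
\begin{equation}\label{e:L1}
\int(|j|+|\sigma|)\lesssim\fd+\sqrt{\fd(1+\rho\theta)} .
\end{equation}
At good points, writing $\eta=\xi-\omega$, we also have $\sigma=\sigma_1+\sigma_2$ with
\begin{equation}\label{e:L2}
\int\big(|j|^2+|\sigma_1|+|\sigma_2|^2\big)\lesssim\fd .
\end{equation}

\subsection{Proof of Proposition~\ref{p:set}}
Let $t_n\to\infty$ and $f_n=f(t_n+\cdot)$. We work on bounded time intervals and pass to subsequences freely. By \eqref{e:H} and \eqref{e:L1}, the corresponding $J$, $j$, $\sigma$ and $\mu_\Gamma$ tend to zero in total variation. Moreover $f_n\rightharpoonup f_\infty$ in $L^1$, and $\cT f_\infty=0$ for $t\in\R$.

By Corollary~\ref{c:comp} the velocity averages of $\chi\Gamma(f_n)$ are compact. Approximating the identity by $\Gamma$ and using \eqref{e:H}, we see that $\int\phi f_n\to\int\phi f_\infty$ in $L^1_z$ for every bounded continuous $\phi(v)$. By \eqref{e:LSI}, for almost every $z$ the Maxwellians $M_{f_n}$ converge narrowly to $f_\infty(z,\cdot)$. If a narrow limit of Maxwellians is a function, then it is a Maxwellian or zero, and the convergence holds in $L^1_v$. Since the densities converge in $L^1_z$, we get $f_n\to f_\infty$ strongly, and $f_\infty=M_{f_\infty}$.

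The same argument shows that the translates $f_\infty(n+\cdot)$ are strongly compact. By the Riemann-Lebesgue lemma they converge weakly to $\bar f_\infty$. But free transport preserves $\|f_\infty(t)-\bar f_\infty\|_1$, so $f_\infty=\bar f_\infty$. Thus $f_\infty$ is a constant Maxwellian $M$. It has mass $1$, momentum $0$ and temperature at most $\theta_0$. The entropy bound keeps its temperature above some $\theta_->0$.

Finally, consider $t\mapsto\iint\chi\,(\Gamma(f_n)-\Gamma(M))^2\,dv\,dx$. It tends to zero in $L^1(-1,1)$. Expanding the square and using \eqref{e:ren}, we see that its derivative tends to zero in total variation. So it tends to zero in $L^\infty(-1,1)$. By \eqref{e:H}, $f_n\to M$ in $L^\infty(-1,1;L^1)$, and by weak continuity $f(t_n)\to M$ in $L^1$.\qed

\subsection{Proof of Proposition~\ref{p:bad}}
Fix $\chi\ge0$, $\chi\not\equiv0$. Take $\Gamma$ nondecreasing, with $\Gamma(s)-\log s$ constant on an interval that contains $[M(v)/3,3M(v)]$ for all good $M$ and all $v\in\operatorname{supp}\chi$. Let $\sQ$ be the orthogonal projection of $L^2_v$ onto $\chi\operatorname{span}\{1,v,|v|^2\}$. Its range contains $\chi\Gamma(M)$ for every good $M$. Put $g=\one_I\chi\Gamma(f)$. Since $\Gamma$ is a Lipschitz function of $\sqrt s$, \eqref{e:LSI} gives, for $t\in I$,
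\begin{equation}\label{e:proj}
\|g-\chi\Gamma(M_f)\|^2_{L^2_v}\lesssim\fd,\qquad\|g-\sQ g\|_{L^2_v}^2\lesssim\fd+\one_E .
\end{equation}

\step{High frequencies.} Given $\delta'\in(0,1)$, choose $\kappa$ with $\|\sQ(1-S_\kappa)\|^2\le\delta'$, and let $\kappa'=\delta'\kappa$. Apply Lemma~\ref{l:avg}, using \eqref{e:L1} at bad points and \eqref{e:L2} at good points. The endpoints of $I$ contribute measures of bounded mass. For $k\ge1$ we obtain
\[
\|P_k\sQ g\|_2^2\le C\delta'\|P_kg\|_2^2+\frac{C_{\delta'}}k\Big(1+|E_I|+\int_{E_I}\rho\theta\,dz+\|P_kg\|_2\Big).
\]
By \eqref{e:proj}, $\|P_kg\|_2^2\le\|P_k\sQ g\|_2^2+C(1+|E_I|)$. Hence, for every small $\delta'$,
\begin{equation}\label{e:high}
\|P_k\sQ g\|_2^2\le C\delta'(1+|E_I|)+\frac{C_{\delta'}}k\Big(1+|E_I|+\int_{E_I}\rho\theta\,dz\Big).
\end{equation}

\step{Detection of bad points.} There is $c>0$ such that, at every bad point and for every $M\in\cM$,
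\begin{equation}\label{e:sep}
\|\sQ\chi(\Gamma(M_f)-\Gamma(M))\|_{L^2_v}\ge c .
\end{equation}
In vacuum this holds because $\Gamma(M)\ge1$ on $\operatorname{supp}\chi$. Otherwise let $P=\log(M_f/M)$, so that $\chi P$ is in the range of $\sQ$. The set $\cM$ is compact and lies in the interior of the set of good Maxwellians, so $\|\chi P\|_2\gtrsim1$. By the monotonicity of $\Gamma$, and since $P$ ranges over a finite-dimensional space,
\[
\int\chi^2(\Gamma(M_f)-\Gamma(M))P\ge\int\chi^2|P|\min(1,|P|)\gtrsim\|\chi P\|_2 .
\]
This proves \eqref{e:sep}.

For fixed $k$, Proposition~\ref{p:set} shows that $(1-P_k)\sQ g(t,x)$ approaches $\{\chi\Gamma(M):M\in\cM\}$ in $L^2_v$ as $t\to\infty$, uniformly in $x$. By \eqref{e:proj} and \eqref{e:sep}, at all sufficiently late bad points we then have $\fd+\|P_k\sQ g\|_{L^2_v}^2\gtrsim1$, with a constant independent of $k$. Thus $|E_I|\lesssim1+\|P_k\sQ g\|_2^2$. It remains to use \eqref{e:high}, taking first $\delta'$ small, then $k$ large, and then $t_\delta$ large.\qed

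\subsection{Proof of the rate \eqref{e:rate}}\label{ss:rate}
We may now use \eqref{e:main} and \eqref{e:finite}. Let $g=\chi\Gamma(f)$, and note that $P_1g=g-\bar g$. By \eqref{e:proj} and \eqref{e:high} with $k=1$, the function
\[
\lambda(t)^2=\int_{\T^3}\fd\,dx+|E_t|+\|g(t)-\bar g(t)\|_2^2
\]
is integrable on $(0,\infty)$. So the times $t\le T$ with $\lambda(t)>T^{-1/4}$ have measure $O(\sqrt T)$.

Let $T$ be large, and let $t\le T$ be any other time. By \eqref{e:proj} there is a good Maxwellian $M_*$ with $\|\chi\Gamma(M_*)-\bar g(t)\|_2\lesssim\lambda(t)$. At good points $\int|M_f-M_*|\lesssim\|\chi\log(M_f/M_*)\|_2$. Together with \eqref{e:LSI} and \eqref{e:proj}, this bounds the integral of $|f-M_*|$ over the good points by $C\lambda(t)$.

The integral of $\rho\log_+\rho$ is bounded by \eqref{e:H}, and $|E_t|\le T^{-1/2}$. Hence $E_t$ carries mass $O(1/\log T)$, and $\|f(t)-M_*\|_1\lesssim1/\log T$. Interpolation with higher moments gives $\|f(t)-M_*\|_{L^1_q}\lesssim(\log T)^{-\beta}$ for every $q$. By the conservation laws, the parameters of $M_*$ are within $C(\log T)^{-\beta}$ of $(1,0,\theta_0)$. This proves \eqref{e:rate}.\qed

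\section{Weighted $H$-theorem}

In this section we prove Proposition~\ref{p:H}. There is nothing to prove in vacuum. We fix a point $z$ at which $\rho>0$ and $\jap v^q\sqrt f\in H^1_v$ for all $q$.

\subsection{Preliminaries}
We have $|\n W|\le W$, together with
\[
\one_\Omega\n f=\n(f-W)_++\one_\Omega\n W,\qquad \one_{\Omega^c}\n f=\n\min(f,W)-\one_\Omega\n W .
\]
So, for smooth vector fields $X$ of polynomial growth,
\begin{equation}\label{e:parts}
\Big|\int_\Omega X\cdot\n f\Big|\le\int_\Omega f(|X|+|\n\cdot X|),\qquad\Big|\int_{\Omega^c}X\cdot\n f\Big|\le\int\min(f,W)(|X|+|\n\cdot X|).
\end{equation}
The same holds with $2W$ in place of $W$. The definitions also give
\begin{equation}\label{e:split}
J=J_w+bf,\qquad J_w=\sqrt{\theta/w}\,f\xi_w,\qquad b=\Big(1-\frac a{\sqrt w}\Big)(v-u),\qquad|\sqrt w-a|\lesssim r^{\frac N2-1}|v-u|\le\sqrt y .
\end{equation}

\begin{lemma}\label{l:hardy}
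We have $\displaystyle\jap u^{N-2}\int_{f>2W}f\min(1,|v-u|^2)\,|\omega|^2\lesssim\fb$.
\end{lemma}
\begin{proof}
Let $\alpha=|v-u|^2/\jap{v-u}^2$ and $X=a\sqrt w\,\alpha\,(v-u)$. Then
\[
a^2\alpha f|\omega|^2=a\alpha f\,\xi_w\cdot\omega-X\cdot\n f .
\]
Since $\jap v\lesssim\jap u\jap{v-u}$, we have $|X|+|\n\cdot X|\lesssim a\sqrt w\,\alpha\jap{v-u}\lesssim\jap u^2y$. Integrate over $\{f>2W\}$, use Young's inequality and \eqref{e:parts}, and divide by $\jap u^2$.
\end{proof}

\subsection{Good points}
By \eqref{e:LSI} and \eqref{e:W}, $\int_\Omega f\jap v^2\lesssim\fd$. Hence also $\int_\Omega f|\eta|^2\lesssim\fd$. The inequality $\int\phi^{10/3}\lesssim\|\phi\|_2^{4/3}\|\n\phi\|_2^2$, applied to $\phi=(\sqrt f-\sqrt K)_+$, then gives
\begin{equation}\label{e:53}
\int_\Omega(f+f^{5/3})\lesssim\fd .
\end{equation}
Write $J=\theta f\n h+fX$ with $X=v-u-\theta\n\jap v^\e$. Since $\one_\Omega f\n h=W\n(f/W-1)_+$, integration by parts yields
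\[
\Pi=\int_\Omega f\big(\theta w|\n h|^2+\theta h\n h\cdot\n w+hX\cdot\n w\big)+\int(f-W)_+\big(wX\cdot\n\jap v^\e-\n\cdot(wX)\big).
\]
As $u$ and $\theta$ are bounded, the last bracket is at least $\frac\e2\varphi-C$, and $X\cdot\n w\ge w-C$. The first bracket is therefore at least
\[
\tfrac12\theta w|\n h|^2-h\big(Ch\jap v^{N-2}+C-w\big)_+ .
\]
The subtracted term vanishes unless $\jap v^2\lesssim1+h$. In that case $h\le\log_+f+\jap v^\e$ implies $h+\jap v^2\lesssim1+\log_+f$, so the term is $\lesssim1+f^{2/3}$. By \eqref{e:53},
\[
\Pi\ge\frac12\int_\Omega\theta wf|\n h|^2+\frac\e4\,\fp-C\fd .
\]
Since $|\xi_w|^2+y\lesssim\theta w|\n h|^2+w$, this implies \eqref{e:Hgood}.

\subsection{Bad points}
Let $p=\int fyr^\e$. Since $wh=w\log(f/K)+\varphi$,
\[
\Pi=\int_\Omega wf\,\xi\cdot\eta+\int_\Omega J\cdot\n\varphi+\int_\Omega\log(f/K)\,J\cdot\n w=:\Pi_1+\Pi_2+\Pi_3 .
\]
The contributions of $\Omega^c$ will be bounded by
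\begin{equation}\label{e:low}
\mathfrak l:=\int\min(f,W)\,w\,(1+y)\le C+\int fyr^{\e/2}.
\end{equation}
To see this inequality, note that where $w>r^{\e/2}$ the quantity $y\le2r^N$ is bounded by a power of $\jap v$, which is integrable against $wW$.

\step{Entropy term.} With $X=(a^2-(\sqrt w-a)^2)(v-u)$ we have the identity
\[
wf\,\xi\cdot\eta=f|\xi_w|^2-a^2f|\omega|^2-X\cdot\n f .
\]
Over the whole space the terms of size $a^2\rho$ cancel. Indeed, by \eqref{e:split},
\[
\int\big(a^2f|\omega|^2+X\cdot\n f\big)=\int f\,\n\cdot\big((\sqrt w-a)^2(v-u)\big)\lesssim\int fy .
\]
Moreover $|X|+|\n\cdot X|\lesssim(a\sqrt w+w)\jap{v-u}\lesssim w\jap{v-u}^{N/2+1}\lesssim w(1+y)$. So \eqref{e:parts} gives
\[
\Pi_1\ge\int_\Omega f|\xi_w|^2-C\int fy-C\mathfrak l .
\]

\step{Moment term.} By \eqref{e:parts} and $\int f(v-u)=0$,
\[
\Pi_2\ge\int f\,(v-u)\cdot(\n\varphi(v)-\n\varphi(u))-\theta\int f\Delta\varphi-C\mathfrak l .
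\]
By convexity the first integral is $\gtrsim\int f|v-u|^2(\jap v+\jap u)^{N-2+\e}$. This dominates $p$, because $r\lesssim\jap u+|v-u|+\sqrt\theta$ and $\rho\theta^{q/2}\le\int f|v-u|^q$ for $q\ge2$.

In the second integral $\Delta\varphi\lesssim\jap v^{N-2+\e}$. The region $\jap v^2\le\delta\theta$ contributes $O(\delta^{\e/2}p)$, and its complement contributes $O(\fe/\delta)$. Fixing $\delta$ small, we get
\[
\Pi_2\ge c_Np-C_N\fe-C\mathfrak l,
\]
where $c_N$ and $C_N$ depend only on $N$.

\step{Flux term.} By \eqref{e:split}, $|J\cdot\n w|\lesssim f(|\xi_w|\sqrt y+y)$. Hence
\[
|\Pi_3|\le\frac12\int_\Omega f|\xi_w|^2+C\int fy\,(1+\log^2f).
\]

\step{Lower order terms.} We have $\fb\le\int_\Omega f|\xi_w|^2+p$ and $\rho\theta\le p$. In view of \eqref{e:low}, the bound \eqref{e:Hbad} follows with $C_0=C_N+1$ once we show that, for every $\delta>0$,
\begin{equation}\label{e:lot}
\int fy\,(r^{\e/2}+\log^2f)\le\delta\,(p+\fe+\fb)+C_\delta .
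\end{equation}
Consider first $\int fyr^{\e/2}$. The region $r\ge r_0$ contributes at most $r_0^{-\e/2}p$. If the region $r<r_0$ is not empty, then $\theta\le r_0^2$. It then contributes at most
\[
C(r_0)\rho\theta\le C'(r_0)\int f\min(\theta,1)\le C'(r_0)\big(L^{-\e}\fe+C_L\big)
\]
for any $L$, where we have split the integral at $\jap v+f=L$. Taking $r_0$ and then $L$ large settles this term.

For the logarithm let $A=4N/\e$ and $L\ge2K$. Where $f\le r^{-A}$, we have $fy\log^2f\lesssim r^N\sqrt f\le\jap v^{-4}$. Where $r^{-A}<f\le Lr^A$, we have $\log^2f\le C_Lr^{\e/2}$, which is the case just treated. Suppose finally that $f>Lr^A$. If $\min(1/\theta,|\omega|^2)\le f^{\e/2}$, then $|v-u|^2\le r^2f^{\e/2}\min(\theta,1)$. Otherwise $|v-u|^2\le f^{-\e/2}\min(1,|v-u|^2)|\omega|^2$. Since $\theta\le r^2\min(\theta,1)$ and $r^N\le f^{\e/4}$, in both cases
\[
y\log^2f\le f^{-\e/4}\log^2f\,\big(2f^\e\min(\theta,1)+\min(1,|v-u|^2)|\omega|^2\big).
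\]
By Lemma~\ref{l:hardy} this region contributes $o(1)(\fe+\fb)$ as $L\to\infty$. This proves \eqref{e:lot} and Proposition~\ref{p:H}.\qed

\section{Dispersion of level sets}

In this section we prove Proposition~\ref{p:disp}. Put $\gamma=4\e=1/300$ and
\[
\fb'=\fb+\one_E,\qquad\cB=1+\int_{I\times\T^3}\fb'\,dz+\|\one_I\mu_N\| .
\]

\subsection{Dyadic decomposition}
Split the integral defining $\fe$ into the classes $\{R\le\jap v<2R,\ 2F\le f<4F\}$, where $R\ge1$ and $F>0$ are powers of $2$. For each class set
\[
G=FR^{N-2},\qquad\Lambda=R+F,\qquad\ell=(GR^2)^{-1/3}.
\]
A class contributes at most $CGR^5\Lambda^\e$ to $\fe(z)$. So, for any fixed $\Lambda_0$, the classes with $G<R^{-6}$ or $\Lambda\le\Lambda_0$ contribute at most $C(\Lambda_0)|E_I|$ to $\int_{E_I}\fe\,dz$.

We now fix a class with $G\ge R^{-6}$ and $\Lambda>\Lambda_0$, where $\Lambda_0$ is large. Implicit constants do not depend on the class or on $\Lambda_0$. We will repeatedly use
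\begin{equation}\label{e:GR}
GR^7\ge\max(R,F)\ge\Lambda/2 .
\end{equation}
Let $\chi=\chi_0(\jap v/R)$, where $\chi_0$ is smooth and $\one_{[1,2]}\le\chi_0\le\one_{[1/2,4]}$. Let $0\le\Gamma\le1$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Define
\[
g=\one_I\,\chi^2\,\Gamma(f/F),\qquad\Sigma_z=\{v\in\operatorname{supp}\chi:f>F\},\qquad m(z)=G|\Sigma_z| .
\]
Then $g=1$ on our class. The hypothesis on the moment of order $N$ gives
\begin{equation}\label{e:vol}
\|g(t)\|_1\lesssim\ell^3 .
\end{equation}
For large $\Lambda_0$ we have $F\ge2W$ on $\operatorname{supp}\chi$. Therefore
\begin{equation}\label{e:m1}
G\int_{\Sigma_z}(\theta+|v-u|^2)\lesssim\fb,\qquad\text{and in particular}\quad\theta m\lesssim\fb .
\end{equation}
At good points this gives $m\lesssim R^{-2}\fb$. At bad points, splitting at $|v-u|=G^{-1/5}$ gives $m\lesssim G^{2/5}(1+\fb)$. Thus
\begin{equation}\label{e:m2}
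m\lesssim G^{2/5}\fb'\,\one_E+R^{-2}\fb\,\one_{E^c}.
\end{equation}

\subsection{The renormalized equation}
Let $\kappa'=\Lambda^\gamma\ell/R$.

\begin{lemma}\label{l:src}
We have $\cT g=\n\cdot j+\sigma$, where
\begin{equation}\label{e:src}
G\|j\|_1\lesssim R^{-1}\cB,\qquad G\|\sigma\|\lesssim G^{1/5}R^{-4/5}\cB .
\end{equation}
Moreover, at almost every $z$,
\begin{equation}\label{e:reg}
G\theta\|\n g\|_{L^2_v}^2\lesssim m+R^{-2}\fb,\qquad G\|(1-S_{\kappa'})g\|_{L^2_v}^2\lesssim\Lambda^{2\gamma}G^{8/25}\fb' .
\end{equation}
\end{lemma}

\begin{proof}
Put $Y=y/R^N$, so that $G\int_{\Sigma_z}Y\le R^{-2}\fb$. On $\operatorname{supp}\chi$ we have, by \eqref{e:split},
\[
\sqrt\theta+|v-u|\lesssim R\sqrt Y,\qquad|1-a/\sqrt w|\lesssim\sqrt Y,\qquad|b|\lesssim RY,\qquad|\n\cdot b|\lesssim\sqrt Y+Y .
\]

\step{Gradient.} Let $\fI=R^{N-2}\int_{F<f<2F}\chi^2f|\eta|^2$. We use the identities
\[
f|\eta|^2=f\eta\cdot\xi_w/\sqrt w-(v-u-b)\cdot\n f,\qquad\one_{F<f<2F}\n f=\n\min((f-F)_+,F).
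\]
Integration by parts gives $\fI\lesssim R^{-1}\sqrt{\fI\fb}+G\int_{\Sigma_z}(1+Y)$. Hence $\fI\lesssim m+R^{-2}\fb$. Since $G\theta\|\n g\|_{L^2_v}^2\lesssim\fI+R^{-2}\theta m$, the first bound in \eqref{e:reg} follows from \eqref{e:m1}.

\step{Sources.} Let $\Phi=\chi^2\Gamma(s/F)$ and $\psi=\chi^2\Gamma'(f/F)/F$. Insert $J=J_w+bf$ into \eqref{e:mu}, and put the drift in divergence form. For $t\in I$ this gives
\[
j=\psi J_w+bg,\qquad\sigma=-J_w\cdot\n\psi-\Gamma(f/F)\,b\cdot\n\chi^2+(f\psi-g)\n\cdot b-\mu_\Phi .
\]
Here $G|j|\lesssim R^{-1}f(|\xi_w|^2+y)\one_{\Sigma_z}$, which is the first bound in \eqref{e:src}. By \eqref{e:m2}, the first three terms of $G\sigma$ have $L^1_v$-norm
\[
\lesssim R^{-1}\sqrt{(\fI+m)\fb}+R^{-2}\fb\lesssim(G^{1/5}R^{-1}+R^{-2})\,\fb' .
\]
The functions $\Psi_N\pm cFR^N\Phi$ are convex in $s$ for a small $c$, so $G|\mu_\Phi|\lesssim R^{-2}\mu_N$ by \eqref{e:compare}. The endpoints of $I$ add to $G\sigma$ measures of mass $\lesssim G\ell^3=R^{-2}$. As $R^{-2}\le G^{1/5}R^{-4/5}$, we obtain \eqref{e:src}.

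\step{Small velocity scales.} The left side of the second bound in \eqref{e:reg} is at most $m$. By \eqref{e:m2} and $R^{-2}\le\min(1,G^{1/3})$, this suffices if $G\le1$ or if $z$ is good. So let $G>1$ and let $z$ be bad.

If $\theta\ge G^{-44/75}$, we use $\kappa'\le\Lambda^\gamma G^{-1/3}$ and the gradient bound:
\[
G\|(1-S_{\kappa'})g\|_{L^2_v}^2\le G\kappa'^2\|\n g\|_{L^2_v}^2\lesssim\Lambda^{2\gamma}G^{-\frac23+\frac{44}{75}+\frac25}\,\fb'=\Lambda^{2\gamma}G^{8/25}\fb' .
\]
If $\theta<G^{-44/75}$, let $\lambda=G^{-17/75}$, and split $\Sigma_z$ at $|v-u|=\lambda$ and at $|v-u|=1$. If the middle part is not empty, then $\jap u\sim R$, and we estimate it by Lemma~\ref{l:hardy}. For the outer part we use \eqref{e:m1}. This gives
\[
m\lesssim G\lambda^3+\theta\lambda^{-4}\fb+\fb\lesssim G^{8/25}\fb' .\qedhere
\]
\end{proof}

\subsection{Averaging}
For $\tau\le4R^2$ a power of $2$, let $Z_\tau=\{z\in E_I:\tau/2<\min(\theta,4R^2)\le\tau\}$. The contribution of our class to $\int_{E_I}\fe\,dz$ is at most
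\begin{equation}\label{e:sum}
C(N)\,\Lambda^\e\sum_\tau\tau G\,\big|\{g=1\}\cap(Z_\tau\times\R^3)\big| .
\end{equation}
By \eqref{e:m2}, the terms of the sum with $\tau\le G^{-2/5}\Lambda^{-\gamma/2}$ add up to $O(\Lambda^{-\gamma/2}\cB)$. There are $O(\log\Lambda)$ other terms. For each of them set
\[
\kappa^2=\tau\Lambda^{-\gamma/2},\qquad k=c_2\kappa/\ell,
\]
where $c_2$ is a small constant fixed below. Then $G^{-1/5}\Lambda^{-\gamma/2}\le\kappa\le2R$. By \eqref{e:GR}, $\kappa'/\kappa\le\Lambda^{3\gamma/2}G^{-2/15}R^{-5/3}\le1$, and $\log(2\kappa/\kappa')\lesssim\log\Lambda$. We decompose
\begin{equation}\label{e:dec}
g=(1-S_\kappa)g+P_kS_\kappa g+(1-P_k)S_\kappa(g-\bar g)+S_\kappa\bar g .
\end{equation}

\step{Oscillation in velocity.} On $Z_\tau$ we have $\tau\le2\theta$. By \eqref{e:reg} and \eqref{e:m1},
\[
\tau G\int_{Z_\tau}\|(1-S_\kappa)g\|_{L^2_v}^2\,dz\lesssim\kappa^2\int_{Z_\tau}(m+R^{-2}\fb)\,dz\lesssim\frac{\kappa^2}\tau\,\cB=\Lambda^{-\gamma/2}\cB .
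\]

\step{High spatial frequencies.} By Lemmas~\ref{l:avg} and \ref{l:src},
\begin{align*}
\kappa^2G\|P_kS_\kappa g\|_2^2&\lesssim\kappa\kappa'G\|(1-S_{\kappa'})g\|_2^2+\frac\ell{\kappa'}\,G\|j\|_1+\ell\,G\|\sigma\|\log\Lambda\\
&\lesssim\Big(\Lambda^{3\gamma}G^{-\frac1{75}}R^{-\frac23}+\Lambda^{-\gamma}+G^{-\frac2{15}}R^{-\frac{22}{15}}\log\Lambda\Big)\cB\lesssim\Lambda^{-\gamma}\cB .
\end{align*}
The last step uses \eqref{e:GR} and $3\gamma-1/75=-\gamma$. Hence $\tau G\|P_kS_\kappa g\|_2^2\lesssim\Lambda^{-\gamma/2}\cB$.

\step{Low spatial frequencies.} The third term of \eqref{e:dec} contains $O(k^3)$ Fourier modes in $x$. Each of them is $O(\ell^3/\kappa^3)$ in the supremum norm, by \eqref{e:vol}. So this term is $O(c_2^3)$, and we fix $c_2$ to make it at most $1/4$ in absolute value.

\step{The mean.} If $F\ge R$, then $G\ge\Lambda/2$, and $|S_\kappa\bar g|\lesssim\ell^3/\kappa^3\le G^{-2/5}\Lambda^{3\gamma/2}$. Thus $|S_\kappa\bar g|\le1/4$ for large $\Lambda_0$.

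If $F<R$, write $\bar g=g_1+g_2$, where $g_1=\int_{E_t}g\,dx$. Since $0\le g_1\le\varsigma$, we have $|S_\kappa g_1|\le1/4$ for a suitable absolute constant $\varsigma_0$. Since $0\le g_2\le1$, we have $\|S_\kappa g_2(t)\|_2^2\le\|g_2(t)\|_1$.

\step{Summation.} On $\{g=1\}$ we have shown that
\[
\tfrac12\le|(1-S_\kappa)g|+|P_kS_\kappa g|+\one_{F<R}|S_\kappa g_2| .
\]
Square this and integrate over $\{g=1\}\cap(Z_\tau\times\R^3)$. The sets $Z_\tau$ are disjoint subsets of $E_I$, so \eqref{e:sum} is at most
\[
C\Lambda^{-\e}(\log\Lambda)\,\cB+C(N)\,\varsigma\,R^{N+\e}F\int_{E_I^c}|\Sigma_z|\,dz .
\]
There are $O(i^2)$ classes with $G\ge R^{-6}$ and $\Lambda\sim2^i$. So the first terms add up to at most $\delta\cB$ if $\Lambda_0$ is large. For the second terms, recall that $\Sigma_z\subset\{f>2W\}$, that $\sum_{F<f}F\le2f$, and that each $v$ lies in at most four shells. So they add up to at most $C_*\varsigma\int_{E_I^c}\fp\,dz$, with $C_*$ depending only on $N$. This proves Proposition~\ref{p:disp}.\qed

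\section{Further comments}

Theorem~\ref{t:main} does not assert convergence in relative entropy, nor a rate at each fixed time. Its constants are not explicit, because Proposition~\ref{p:set} rests on compactness. The logarithm in \eqref{e:rate} comes from the mass carried by $E_t$, which we control only through the entropy. A time-uniform bound on $\rho$ in some $L^p$, $p>1$, would turn \eqref{e:rate} into an algebraic rate by the same proof. We do not know whether such a bound holds.

We have also used that the collision frequency is constant. Frequencies that grow with the density, as for the Landau equation, are not covered.

\section{Appendix: an averaging estimate at two velocity scales}

The multiplier below is a truncation of the one introduced in \cite{JLT}, see also \cite{AL}.

\begin{lemma}\label{l:avg}
Let $g$ be bounded and compactly supported in $\R\times\T^3\times\R^3$. Suppose $\cT g=\n\cdot(j_1+j_2)+\sigma_1+\sigma_2$, where $j_1\in L^1$, $\sigma_1$ is a finite measure, and $j_2,\sigma_2\in L^2$. Then, for $k>0$ and $0<\kappa'\le\kappa$,
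\[
\kappa\|P_kS_\kappa g\|_2^2\lesssim\kappa'\|P_k(1-S_{\kappa'})g\|_2^2+\frac{\|g\|_\infty}k\Big(\frac{\|j_1\|_1}{\kappa'}+\|\sigma_1\|\log\frac{2\kappa}{\kappa'}\Big)+\frac{\|P_kg\|_2}k\Big(\frac{\|j_2\|_2}{\kappa'}+\|\sigma_2\|_2\Big),
\]
with an absolute constant.
\end{lemma}

\begin{proof}
We may mollify in $(t,x)$, since this commutes with $\cT$. Let $(n,\zeta)$ be the variables dual to $(x,v)$. Define $\mathsf m=A(D_x)\cdot B(D_v)$, where
\[
A(n)=(1-\phi_0(n/k))^2\frac n{|n|^2},\qquad B(\zeta)=\frac{\zeta}{(\kappa^{-2}+|\zeta|^2)^{1/2}}\,\phi_0(\kappa'\zeta/2).
\]
Decompose both symbols dyadically. The kernel of $A$ has $L^1$-norm $O(1/k)$ on $\R^3$, and hence on $\T^3$ after periodization. The kernel of $B$ and its gradient have $L^1$-norms $O(\log(2\kappa/\kappa'))$ and $O(1/\kappa')$. By Plancherel's theorem, $\|\mathsf mg\|_2+\kappa'\|\n\mathsf mg\|_2\lesssim\|P_kg\|_2/k$. So $|\langle\cT g,\mathsf mg\rangle|$ is bounded by the last two terms in the statement.

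On the Fourier side $\cT=\partial_t-n\cdot\n_\zeta$. With $\nu=n/|n|$ we get
\[
2\langle\cT g,\mathsf mg\rangle=\sum_{n\ne0}\iint(1-\phi_0(n/k))^2\,\nu\cdot\n_\zeta(\nu\cdot B)\,|\hat g|^2\,d\zeta\,dt .
\]
Now
\[
\nu\cdot\n_\zeta\frac{\nu\cdot\zeta}{(\kappa^{-2}+|\zeta|^2)^{1/2}}\ge\frac{\kappa^{-2}}{(\kappa^{-2}+|\zeta|^2)^{3/2}} .
\]
Therefore $\nu\cdot\n_\zeta(\nu\cdot B)\ge c\kappa\one_{|\zeta|\le2/\kappa}-C\kappa'\one_{|\zeta|\ge2/\kappa'}$, and the lemma follows.
\end{proof}

The classical compactness of velocity averages is a consequence.

\begin{corollary}\label{c:comp}
Let $g_n$ be uniformly bounded and supported in a fixed compact set. Suppose $\cT g_n=\n\cdot j_n+\sigma_n$ with $\|j_n\|_1+\|\sigma_n\|$ bounded. Then $\int\phi g_n$ is relatively compact in $L^2_z$ for every $\phi\in L^2_v$.
\end{corollary}

\begin{proof}
By density we may replace $\phi$ with $S_\kappa\phi$, where $\phi\in C_c^\infty$. Taking $\kappa'$ small and then $k$ large in Lemma~\ref{l:avg} makes the high frequencies in $x$ uniformly small. By the equation, each of the finitely many remaining modes is bounded in $BV$ as a function of $t$.
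\end{proof}

\end{document}
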